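\documentclass[11pt,english]{article}
\usepackage[T1]{fontenc}
\usepackage{babel,amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}

\title{Biembeddings for arbitrary Steiner triple systems\\ and Latin squares of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two Steiner triple systems, or two Latin squares, are biembedded when their triples are the two colour classes of faces of a triangulated closed surface. We prove that every Steiner triple system of sufficiently large order $n$ can be biembedded with some other system in a nonorientable surface, and in an orientable surface whenever Euler's formula allows it, that is for $n\equiv 3,7 \pmod{12}$. We also prove that every Latin square of sufficiently large order can be biembedded. Such results were known for special families and small orders. Both statements come from a theorem on triangle decompositions of quasirandom oriented graphs, in which the only obstruction is the sign of a permutation.
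\end{abstract}

\section{Introduction and statement of the results}

This paper asks which Steiner triple systems, and which Latin squares, occur as half of the faces of a triangulated surface.

A Steiner triple system of order $n$, or STS$(n)$, is a decomposition of the edges of $K_n$ into triangles. It exists if and only if $n\equiv1,3\pmod 6$. A Latin square of order $n$ is a decomposition of the edges of $K_{n,n,n}$ into triangles. If $A$ is a family of edge-disjoint triangles and $v$ is a vertex, we denote by
\[A_v:=\{xy:\ \{v,x,y\}\in A\}\]
the matching that $A$ induces on the neighbours of $v$. Take two decompositions $A$ and $B$ of the same connected graph, and glue a face on every triangle of each. The result is a closed surface exactly when $A_v\cup B_v$ is a single cycle for every $v$. In this case $(A,B)$ is a \emph{biembedding}, and $B$ is a \emph{mate} of $A$.

Biembeddings appear in the proof of the Map Colour Theorem, and the orders for which \emph{some} system has a mate are known.

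\begin{theorem}\cite{Ringel,Youngs,GKo}
For every $n\equiv3,7\pmod{12}$, some pair of STS$(n)$ has an orientable biembedding. For every $n\equiv1,3\pmod 6$ with $n\ge9$, some pair of STS$(n)$ has a nonorientable biembedding.
\end{theorem}

By Euler's formula, the first congruence is necessary. The question whether \emph{every} system, and every Latin square, has a mate runs through the work of Grannell, Griggs and their coauthors. We refer to the survey \cite{GG}. Positive answers have come from algebraic constructions and from computer searches, for example the following ones.

\begin{proposition}\cite{BGG,GGK15,GKn}
Each of the $80$ systems of order $15$ has both an orientable and a nonorientable biembedding. The Cayley table of every finite abelian group other than $C_2\times C_2$ has a mate.
\end{proposition}

For an arbitrary system, the results we know concern the opposite extreme: all its triples can be made faces of an orientable embedding with one large additional face \cite{GGS}. This remains true if the orientations of the triples are prescribed, and also for Latin squares of odd order \cite{GMS}.

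We will answer the question positively for \textbf{all} systems and \textbf{all} Latin squares of large order. To treat them together, we work with oriented graphs, that is directed graphs without loops or pairs of opposite arcs. \emph{In an oriented graph, a triangle will always be a directed $3$-cycle, and a decomposition will be a partition of the arcs into triangles.}

\begin{assumption}\label{ass}
Our oriented graphs are in one of two settings:
\begin{itemize}
\item[(a)] the vertex set $V$ has $n$ elements;
\item[(b)] $V$ is the union of three classes $V_i$, $i\in\mathbb Z_3$, of size $n$, and every arc goes from some $V_i$ to $V_{i+1}$.
\end{itemize}
\end{assumption}

Throughout, $h\ge40$ is the absolute constant of Theorem \ref{th:keevash} below.

\begin{definition}
For $X,Y\subset V$, let $N_G(X,Y)$ be the set of vertices $z$ such that $x\to z$ for all $x\in X$ and $z\to y$ for all $y\in Y$. The graph $G$ is \emph{$(d,\eps)$-typical} if
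\[|N_G(X,Y)|=(1\pm\eps)\,d^{|X|+|Y|}\,n\]
for all disjoint $X,Y$ with $1\le|X|+|Y|\le h$. In setting (b), this is only required when $X\subset V_{i-1}$ and $Y\subset V_{i+1}$ for some $i$.
\end{definition}

Our main theorem reads as follows.

\begin{theorem}\label{th:main}
For every $d\in(0,1]$ there exist $\eps>0$ and $n_0$ with the following property. Let $G$ be $(d,\eps)$-typical, with $n\ge n_0$ and $|E(G)|\equiv|V|\pmod2$. Then for every decomposition $A$ of $G$ there is a decomposition $B$ of $G$ such that $A_v\cup B_v$ is a single cycle for every $v\in V$.
\end{theorem}

\begin{corollary}\label{cor:sts}
If $n$ is large enough, every STS$(n)$ has a biembedding in a nonorientable surface. If moreover $n\equiv3,7\pmod{12}$, it has a biembedding in an orientable surface.
\end{corollary}

\begin{corollary}\label{cor:latin}
Every Latin square of large enough order has a biembedding in an orientable surface. In particular, this holds for the Cayley tables of all but finitely many finite groups.
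\end{corollary}

The parity condition in Theorem \ref{th:main} is best seen on permutations. Let $\sigma_A$ be the permutation of $E(G)$ sending each arc to the next arc of its triangle in $A$, and define $\sigma_B$ likewise. Then $\sigma_A^{-1}\sigma_B$ sends an arc $x\to v$ to the arc $x'\to v$, where $x'$ is two steps further along $A_v\cup B_v$. So the cycles of $\sigma_A^{-1}\sigma_B$ correspond to the cycles of all the graphs $A_v\cup B_v$. This permutation is a product of $3$-cycles, hence even, and its number of cycles satisfies
\begin{equation}\label{eq:parity}
\#(\sigma_A^{-1}\sigma_B)\equiv|E(G)|\pmod 2.
\end{equation}
Thus the condition is necessary.

Existence theorems for designs provide decompositions $B$, but do not control the cycles of $\sigma_A^{-1}\sigma_B$. We build $B$ by the scheme used by Keevash \cite{K1}: set aside a sparse reserve, cover almost all other arcs, and finish inside the reserve. We also use the regularity boosting idea of Glock, K\"uhn, Lo and Osthus \cite{GKLO}. Local exchanges of faces in triangular embeddings were studied in \cite{trades}. We add three ingredients:
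\begin{itemize}
\item \emph{wires}, which replace the unknown matchings $A_v$, on a sparse set of arcs, by matchings of our choice;
\item an almost complete packing that closes no cycle, so that the remaining cycles have to meet the reserve;
\item \emph{switches}, which can merge any even number of cycles meeting the reserve into the main cycles at their vertices, with no side effect.
\end{itemize}

\section{Technical lemmas}

We fix an oriented graph $G$ as in Assumption \ref{ass} and a decomposition $A$. We will use the following vocabulary.

\begin{itemize}
\item The triangles of $A$ are called \emph{blocks}. Two vertices lie in at most one block.
\item A \emph{packing} is a family $P$ of arc-disjoint triangles. We write $\Delta(P)$ for the largest number of its triangles through one vertex.
\item The \emph{link} of $v$ is the multigraph $L_v(P):=A_v\cup P_v$. Each of its edges joins an out-neighbour of $v$ to an in-neighbour. The edges of $P_v$ are the \emph{corners} of $P$ at $v$. The components of the link are cycles, possibly of length two, and paths. The ends of the paths are the vertices $x$ such that the arc between $v$ and $x$ is not covered by $P$.
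\item We denote by $\#(P)$ the total number of cycles in all the links. For example, $\#(\emptyset)=0$ and $\#(A)=|E(G)|$. For a decomposition $B$, we have $\#(B)=\#(\sigma_A^{-1}\sigma_B)$.
\item The notation $a\ll b$ means that $a>0$ is small enough in terms of $b$ and $d$. The integer $n$ is always large in terms of all constants.
\end{itemize}

Deleting at most $\kappa n$ arcs at each vertex of a $(d,\eps)$-typical graph leaves a $(d,\eps+h\kappa d^{-h})$-typical graph. By \emph{concentration}, we mean the following case of the bounded differences inequality \cite{McD}. A function of $O(n)$ independent variables, each of which can change it by $O(1)$, is within $n^{2/3}$ of its mean with probability $1-\exp(-\Omega(n^{1/3}))$.

We rely on two external results.

\begin{theorem}\cite{K2,K3}\label{th:keevash}
There is an absolute constant $h\ge 40$ such that, for every $d\in(0,1]$, the following holds for $\eps$ small enough and $n$ large enough. A $(d,\eps)$-typical oriented graph has a decomposition as soon as its number of arcs is divisible by $3$ and every vertex has equal in-degree and out-degree.
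\end{theorem}

Setting (a) is the case $r=2$, $q=3$ of Keevash's theorem on decomposing $r$-digraphs into tight $q$-cycles \cite{K3}. Setting (b) is the case $H=K_3$ of his theorem on typical $H$-blowups \cite{K2}. The next statement is a special case of the main theorem of Ehard, Glock and Joos.

\begin{theorem}\cite{EGJ}\label{th:egj}
There is $\zeta>0$ such that the following holds for large $D$. Consider a $3$-uniform hypergraph with maximum degree at most $D$, codegrees at most $D^{1/2}$ and at most $\exp(D^{\zeta^2})$ edges. Given at most $\exp(D^{\zeta^2})$ sets $Z$ of edges, each of size at least $D^{3/2}$, there is a matching $M$ with $|M\cap Z|=(1\pm D^{-\zeta})|Z|/D$ for all of them.
\end{theorem}

Our first lemma takes care of all greedy choices. A \emph{$K$-request} consists of a nonempty set of at most $K$ vertices, its \emph{roots}, and a random set $Q$ of at most $K$ blocks such that
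\begin{itemize}
\item each vertex other than a root lies in a block of $Q$ with probability at most $K/n$;
\item each block belongs to $Q$ with probability at most $K/n$, and at most $K/n^2$ if it contains no root.
\end{itemize}

\begin{lemma}\label{lem:greedy}
For all $K\ge1$ and $\kappa'>0$ there is $\kappa>0$ with the following property. Let $F\subset A$ satisfy $\Delta(F)\le\kappa n$, and consider a family of $K$-requests in which each vertex is a root at most $\kappa n$ times. Then one can choose an outcome of each request so that these outcomes and $F$ are pairwise disjoint sets of blocks, whose union $F'$ satisfies $\Delta(F')\le\kappa' n$.
\end{lemma}

\begin{proof}
Put $\theta=\min(\kappa'/2,1/(8K^2))$. We treat the requests in turn. A block is \emph{taken} if it is in $F$ or in an outcome already chosen. A vertex is \emph{heavy} if it lies in at least $\theta n$ taken blocks. Our rule is to choose an outcome containing no taken block and no heavy vertex other than a root.

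There are at most $3\kappa n^2$ requests. So at most $4K\kappa n^2$ blocks are ever taken, and at most $12K\kappa n/\theta$ vertices are heavy. While the rule is followed, each vertex lies in at most $\theta n+K+K\kappa n\le2\theta n$ taken blocks. The next request therefore breaks the rule with probability at most
\[\frac{12K\kappa n}{\theta}\cdot\frac Kn+2K\theta n\cdot\frac Kn+4K\kappa n^2\cdot\frac K{n^2},\]
which is less than $1$ for small $\kappa$.
\end{proof}

Let $W$ be a set of arcs. A \emph{wiring} of $W$ is a choice, for each vertex $v$, of a matching $\Omega_v$ between some out-neighbours and some in-neighbours of $v$ in $W$. Matched vertices need not be adjacent. Every sparse wiring can be realised inside the links.

\begin{lemma}\label{lem:wire}
Let $\eps\ll d$ and $\kappa\ll\kappa'$, and let $G$ be $(d,\eps)$-typical. Let $F\subset A$ satisfy $\Delta(F)\le\kappa n$. Let $W$ be a set of arcs lying in pairwise distinct blocks of $F$, and let $\Omega$ be a wiring of $W$. Then there is a packing $C$ with $\Delta(C)\le\kappa'n$ such that:
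\begin{enumerate}
\item $C$ covers no arc of $W$, and no arc of a block of $F$ that has no arc in $W$;
\item for each $xy\in\Omega_v$, the link $L_v(C)$ contains a path from $x$ to $y$, called a \emph{wire};
\item for every packing $S$ with arcs in $W$, the cycles of $L_v(S\cup C)$ are exactly the cycles of $S_v\cup\Omega_v$, with each edge of $\Omega_v$ replaced by its wire.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $xy\in\Omega_v$ with $y\to v\to x$. For a neighbour $w$ of $v$, write $w'$ for its partner in $A_v$. We look for three triangles
\begin{equation}\label{eq:wire}
v\to z\to x'\to v,\qquad v\to u\to z'\to v,\qquad v\to y'\to u'\to v.
\end{equation}
They create the path $x,x',z,z',u,u',y',y$ in the link of $v$.

The first triangle exists when $z'$ lies in a set $Z^-$ of $|N_G(\{v\},\{x'\})|\ge d^2n/2$ in-neighbours of $v$. The third exists when $u$ lies in a set $Z^+$ of at least $d^2n/2$ out-neighbours. The second then only requires the arc $u\to z'$. Let $f(w)$ be the number of arcs from $Z^+$ to $w$, where $w$ ranges over $V$ in setting (a) and over the class of $Z^-$ in setting (b). Typicality for sets of size one and two gives
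\[\sum_w\big(f(w)-d|Z^+|\big)^2\le3\eps n^3+n^2.\]
By the Cauchy--Schwarz inequality, at least $d|Z^+||Z^-|-2\sqrt\eps\,n^2\ge d^5n^2/5$ arcs go from $Z^+$ to $Z^-$. For all but $O(n)$ of them, the seven vertices in \eqref{eq:wire} are distinct. We pick one of the latter uniformly.

Call $z\to x'$, $u\to z'$ and $y'\to u'$ the \emph{outer arcs}. Their three blocks and the blocks $vzz'$ and $vuu'$ are five distinct blocks. They form a $K$-request with roots $v,x',y'$ and $K=K(d)$. Indeed, each value of $(z,u)$ has probability $O(n^{-2})$. The block of $u\to z'$ determines $(z,u)$ up to three choices. Each other block contains a root and determines $z$ or $u$. Finally, a given vertex other than a root lies in one of the five blocks for $O(n)$ values of $(z,u)$.

Each vertex is a root of at most $3\kappa n$ of these requests. We apply Lemma \ref{lem:greedy}, and let $C$ consist of all the triangles \eqref{eq:wire}. The only arcs of a wire in blocks of $F$ are $x'\to v$ and $v\to y'$. Since the block $vxx'$ has exactly one arc in $W$, the arc $x'\to v$ is not in $W$, and it is used only by the wire attached to $x$ at $v$. The same holds for $v\to y'$. So $C$ is a packing, points 1 and 2 hold, and $\Delta(C)\le\Delta(F')\le\kappa'n$.

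An outer arc is the only arc of its block covered by $S\cup C$. Hence a corner involving an outer arc lies on no cycle. The other corners of $C$ lie on wires, and a cycle that meets a wire contains it. Lastly, if a corner of $S$ at $v$ ends at $x$, the arc between $v$ and $x'$ is covered only when $x$ is matched in $\Omega_v$. This gives point 3.
\end{proof}

Removing the wires will make the graph slightly irregular. The next lemma repairs this. It is a version of the boosting lemma of \cite{GKLO} for our two settings, and its proof uses random fillings of cycles, in the manner of Gromov \cite{Gromov}.

\begin{lemma}\label{lem:boost}
Let $\gamma\ll d$. Let $H$ be $(d,\gamma)$-typical, and assume that in-degree and out-degree differ by at most $n^{2/3}$ at each vertex. Then there is a set $\mathcal T$ of triangles of $H$ such that every arc lies in $(1+o(1))d^2n/2$ of them.
\end{lemma}

\begin{proof}
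Implicit constants depend only on $d$. Let $\tau(e)$ be the number of triangles through the arc $e$, and put $\xi(e)=1-\tau(e)/(d^2n)$, so that $|\xi(e)|\le\gamma$. Let $\partial(v)$ be the sum of $\xi$ over the arcs leaving $v$, minus its sum over the arcs entering $v$. Triangles contribute zero to this difference, so $|\partial(v)|\le n^{2/3}$. We claim that there are real numbers $z_T$, indexed by the triangles, with
\begin{equation}\label{eq:fill}
z_T=O(\gamma/n),\qquad\sum_{T\ni e}z_T=\xi(e)+O(n^{-1/3})\quad\text{for every arc }e.
\end{equation}
Given this, keep each triangle independently with probability $(1+d^2nz_T)/2\in[0,1]$. The expected number kept through an arc is $d^2n/2+O(n^{2/3})$, and concentration ends the proof.

In setting (a), we prove \eqref{eq:fill} in the graph on $V\times\mathbb Z_3$ with arcs $(x,i)\to(y,i+1)$ for $x\to y$, with $\xi$ lifted to it. Averaging over the three lifts of each triangle then gives \eqref{eq:fill} for $H$. Two lifts of one vertex are called \emph{twins}. In setting (b) we keep $H$, and there are no twins. In both cases we now have a tripartite graph in which any set of at most $40$ vertices outside a class, containing no twins, has $\Omega(n)$ common neighbours in that class. Twins are not adjacent and have no common neighbour.

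We identify a walk in the underlying undirected graph with the signed sum of its arcs. Choose a vertex $o$ uniformly. For each $v$, choose a walk $P_v=(o,a_v,b_v,v)$: the vertex $a_v$ is a uniform neighbour of $o$ other than $v$ and its twins, and $b_v$ is a uniform common neighbour of $a_v$ and $v$. For an arc $e=(x\to y)$, we write the closed walk $P_x+e-P_y$, of length seven, as a signed sum of $O(1)$ triangles. In doing so, each \emph{new} vertex is uniform among the required common neighbours, excluding the vertices already used for $e$ and their twins.

Observe that a subwalk $a,w,b$ can be replaced by a path from $a$ to $b$ in the neighbourhood of $w$. This path has one new inner vertex if $a$ and $b$ are in the same class, and two otherwise. We call this \emph{bypassing} $w$. It changes the walk by a signed sum of at most three triangles. Now proceed as follows.
\begin{itemize}
\item Replace each of the seven edges by a path of length two through a new vertex.
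\item Bypass the seven original vertices. The walk now has at most $21$ vertices, all new.
\item Bypass its vertices in the third class. The walk now has at most $31$ vertices, lies in the first two classes and contains no twins.
\item Choose a new common neighbour of all these vertices. The walk is the signed sum of the triangles joining its edges to this vertex.
\end{itemize}
Conditionally on the earlier choices, each random vertex takes any given value with probability $O(1/n)$. So a triangle $T$ containing exactly $j$ of the vertices $x,y$ is used with probability $O(n^{j-3})$. For given $T$, there are $O(n^{2-j})$ such arcs $e$. Multiplying by $\xi(e)$, summing over $e$ and taking expectations, we get
\[\sum_e\xi(e)\,e+\sum_v\partial(v)\,\mathbb E(P_v)=\sum_Tz_T\,T,\qquad z_T=O(\gamma/n).\]
A given arc lies on $P_v$ with probability $O(1/n)$ if it contains $v$, and $O(1/n^2)$ otherwise. Its coefficient in the second sum is thus $O(n^{-1/3})$, which proves \eqref{eq:fill}.
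\end{proof}

\section{Packings that close no cycle}

As a step towards the main theorem, we show that almost all arcs can be covered without creating any cycle, short or long, in any link.

\begin{proposition}\label{prop:acyclic}
Let $\gamma\ll d$, and let $\eta>0$ be arbitrary. Let $P$ be a packing of $G$. Let $H$ be a spanning subgraph of $G$ that has no arc covered by $P$ and satisfies the hypotheses of Lemma \ref{lem:boost}. Then there is a packing $Q$ of $H$ that covers all but at most $\eta n$ arcs of $H$ at each vertex and satisfies $\#(P\cup Q)=\#(P)$.
\end{proposition}

\begin{proof}
Take $\mathcal T$ from Lemma \ref{lem:boost}, and fix an integer $t$ with $14(1+\log t)/t<\eta$. Colour the arcs of $H$ independently and uniformly with $1,\dots,t$. Let $\mathcal T_j$ be the set of triangles of $\mathcal T$ whose three arcs have colour $j$. By concentration, the following holds for all $j$ with probability $1-o(1)$:
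\begin{itemize}
\item each arc of colour $j$ lies in $(1+o(1))d^2n/(2t^2)$ triangles of $\mathcal T_j$;
\item each vertex lies on $\Omega(n)$ arcs of colour $j$, and on at most $3n(t-j+1)/t$ arcs of colour at least $j$.
\end{itemize}
View $\mathcal T_j$ as a hypergraph on the arcs of colour $j$. Its codegrees are at most one. Apply Theorem \ref{th:egj} to the sets $Z_v$ of triangles through $v$, which have size $\Omega(n^2)$. We obtain a packing $M_j\subset\mathcal T_j$ that covers all but $o(n)$ arcs of colour $j$ at each vertex. We choose $M_j$ as a function of the $j$th colour class only, taking it empty if there is no such packing.

We now reveal the colour classes one at a time, and build packings $P=P_0\subset P_1\subset\dots\subset P_t$. Suppose that the arc between $v$ and $x$ is not covered by $P_{j-1}$. Then $x$ is an end of a path of $L_v(P_{j-1})$. If $y$ is the other end, we call the arc between $v$ and $y$ its \emph{partner at $v$}. An uncovered arc has two partners, one at each end. It is \emph{dangerous} at step $j$ if it has colour $j$ and so does one of its partners. We obtain $P_j$ by adding to $P_{j-1}$ the triangles of $M_j$ that have at most one dangerous arc.

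A cycle created at step $j$ would alternate between old paths and new corners. Both arcs of each of these corners would be dangerous. Hence $\#(P_j)=\#(P_{j-1})$.

Given the first $j-1$ colour classes, the partners are determined, and each remaining arc has colour $j$ independently with probability $1/(t-j+1)$. The conditional expectation of the number of dangerous arcs at a vertex is therefore at most
\[\frac{3n(t-j+1)}{t}\cdot\frac{2}{(t-j+1)^2}=\frac{6n}{t(t-j+1)}.\]
This number depends on $O(n)$ colours, each of which changes it by at most three. So, with probability $1-o(1)$, it is at most $7n/(t(t-j+1))$ for all vertices and all $j$. A discarded triangle has two dangerous arcs, so each of its vertices lies on one of them. The number of arcs of $H$ left uncovered at a vertex is thus at most
\[o(n)+\sum_{j=1}^t\frac{14n}{t(t-j+1)}\le\eta n,\]
and we take $Q=P_t\setminus P$.
\end{proof}

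\section{Proof of Theorem \ref{th:main} and of its corollaries}

We begin with the structure that will merge cycles.

\begin{itemize}
\item A \emph{bipyramid} consists of a hexagon $(w_1,\dots,w_6)$ and two \emph{poles}, each joined to all the $w_i$. It has two triangle decompositions: one pole is joined to the edges $w_1w_2,w_3w_4,w_5w_6$ and the other to $w_2w_3,w_4w_5,w_6w_1$. \emph{Flipping} the bipyramid exchanges the two.

\item A \emph{switch} is the union of three bipyramids, with six distinct poles, built on the edge-disjoint hexagons
\[(u,y_1,x_3,y_3,x_4,y_2),\qquad(x_1,y_2,x_3,y_4,x_2,u'),\qquad(x_1,y_3,x_2,y_1,x_4,y_4).\]
Its \emph{terminals} $u$ and $u'$ lie in one hexagon each, while every $x_i$ and every $y_i$ lies in exactly two. Arcs go from $\{u,x_1,\dots,x_4\}$ to $\{u',y_1,\dots,y_4\}$, from there to the poles, and from the poles back to the first set. Flipping the switch means flipping its three bipyramids.

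\item At a pole, we wire $w_2$ to $w_5$ and $w_3$ to $w_6$. Depending on the decomposition, the corners and the wires form the path
\[w_1,w_2,w_5,w_6,w_3,w_4\qquad\text{or}\qquad w_1,w_6,w_3,w_2,w_5,w_4.\]
These two paths have the same ends.

\item In a bipyramid, a vertex of the hexagon has two out-neighbours and two in-neighbours, which we call a \emph{site}. The two decompositions match them in the two possible ways. Given two sites at the same vertex, we form a \emph{junction} by wiring the in-neighbours of the first to the out-neighbours of the second. We get two paths, the \emph{strands}, from the out-neighbours of the first site to the in-neighbours of the second. If both bipyramids are flipped, the pairing of the four ends is unchanged. If exactly one is flipped, the two strands exchange their last ends, and we say that the junction is \emph{crossed}.
\end{itemize}

We prove a slightly stronger form of Theorem \ref{th:main}, which is the case $B_0=\emptyset$. The extra freedom will serve for nonorientable surfaces.

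\begin{proposition}\label{prop:ext}
Let $\eps\ll d$, let $G$ be $(d,\eps)$-typical and let $A$ be a decomposition of $G$. Let $B_0$ be a packing of at most $22$ triangles with $|E(G)|\equiv|V|+\#(B_0)\pmod2$. Then there is a decomposition $B\supset B_0$ such that every link $L_v(B)$ consists of the cycles of $L_v(B_0)$ and exactly one other cycle.
\end{proposition}

\begin{proof}
We choose constants
\[\eps,\eta\ll\eta'\ll p\ll\kappa_1\ll\kappa_2\ll\gamma\ll d.\]

\emph{Step 1: the reserve.} Let $F_0$ be the set of the at most $66$ blocks sharing an arc with $B_0$. Select each other block independently with probability $3p$, and choose a uniform arc in each selected block. Let $R$ be the graph of the chosen arcs.

Take $X,Y$ as in the definition of typicality. For all but $O(1)$ vertices $z\in N_G(X,Y)$, the arcs between $z$ and $X\cup Y$ lie in distinct blocks outside $F_0$, and then $z\in N_R(X,Y)$ with probability $p^{|X|+|Y|}$. Only $O(n)$ blocks meet $X\cup Y$, and each affects at most two vertices $z$. The difference between the two degrees of a vertex in $R$ has mean zero. By concentration, we can fix $R$ so that it is $(pd,2\eps)$-typical, these differences are at most $n^{2/3}$, and each vertex lies in at most $4pn$ blocks that are selected or in $F_0$.

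\emph{Step 2: the switches.} List as $(v_1,r_1),\dots,(v_m,r_m)$ all ordered pairs of vertices adjacent in $R$, so that each arc appears twice. We can arrange that $v_k\ne v_{k+1}$, and in setting (b) that $v_k$ and $v_{k+1}$ are in different classes: go through the arcs of $R$, and list the two ends of each in a suitable order. Add vertices $v_0$ and $v_{m+1}$ subject to the same condition.

For $0\le k\le m$, we want a copy $S_k$ of the switch in $G$ with terminals $v_k$ and $v_{k+1}$. In setting (b), their classes determine which one plays the role of $u$. Embed the other $14$ vertices one at a time, each having an earlier neighbour. Each is chosen uniformly among the unused vertices that have the required arcs and do not form a block with two earlier vertices. The switch has maximum degree $8$, so there are always at least $d^8n/2$ choices.

The $54$ arcs then lie in distinct blocks, which form a $K(d)$-request with roots $v_k,v_{k+1}$. Indeed, once the earlier end of an arc is known, the block of this arc, or its third vertex, determines the later end. If the block contains no root, both ends are random. Each vertex is a root $O(pn)$ times. Lemma \ref{lem:greedy} thus gives switches such that the arcs of $W:=R\cup S_0\cup\dots\cup S_m$ lie in distinct blocks outside $F_0$. These blocks and $F_0$ form a set $F$ with $\Delta(F)\le\kappa_1n$. We choose a decomposition of each bipyramid, and call $S$ the resulting packing.

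\emph{Step 3: the wiring.} We define a wiring $\Omega$ of $W$ by the following rules.
\begin{itemize}
\item In each switch, wire the poles as above, and make a junction of the two sites at each $x_i$ and each $y_i$.
\item For $1\le k\le m$, make a junction $J_k$ of the sites of $S_{k-1}$ and $S_k$ at their terminal $v_k$. Call one of its strands the \emph{main} strand, and the other the \emph{side} strand.
\item At each vertex $v$, wire all the main strands end to end into one path, the \emph{spine} of $v$.
\item At $v_k$, wire $r_k$ to an end of the side strand of $J_k$.
\end{itemize}
The last two rules can be followed because each strand joins an out-neighbour to an in-neighbour. Every vertex meets $R$, so it has a spine. No graph $S_v\cup\Omega_v$ contains a cycle.

Let $C$ be given by Lemma \ref{lem:wire}, with $\Delta(C)\le\kappa_2n$, and put $P=B_0\cup S\cup C$. We have $\#(S\cup C)=0$. Moreover, no block shares arcs with both $B_0$ and $S\cup C$, so no component of a link has corners of both. Hence $\#(P)=\#(B_0)$.

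\emph{Step 4: a first decomposition.} Let $H$ be obtained from $G$ by deleting $R$ and the arcs covered by $P$. It is $(d,\gamma)$-typical. Since $G$ and $P$ are unions of triangles, the two degrees of a vertex in $H$ differ by at most $n^{2/3}$. Let $Q$ be given by Proposition \ref{prop:acyclic}.

For each arc $x\to y$ of $H$ not covered by $Q$, take $z$ uniform in $N_R(\{y\},\{x\})$. The blocks of $y\to z$ and $z\to x$ form a $K(pd)$-request with roots $x,y$. By Lemma \ref{lem:greedy}, we can cover all these arcs $x\to y$ with arc-disjoint triangles, using at most $\eta'n$ arcs of $R$ at each vertex. The rest of $R$ is $(pd,2\eps+h\eta'(pd)^{-h})$-typical. It is the complement of a packing in the decomposable graph $G$, so it meets the divisibility conditions of Theorem \ref{th:keevash}, and it has a decomposition.

We have obtained a decomposition $B_1\supset P\cup Q$ of $G$ in which every triangle outside $P\cup Q$ has at least two arcs in $R$.

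\emph{Step 5: merging the cycles.} Call a cycle of $L_v(B_1)$ \emph{stray} if it is not a cycle of $L_v(B_0)$ and does not contain the spine. As $\#(P\cup Q)=\#(B_0)$, a stray cycle has a corner of a triangle outside $P\cup Q$. One of the two arcs of this corner is in $R$. So the cycle passes through some $r_k$ with $v_k=v$, and therefore contains the side strand of $J_k$. Choose one such $k$ for each stray cycle, and let $I$ be the set of chosen indices. By \eqref{eq:parity},
\[|I|=\#(B_1)-\#(B_0)-|V|\equiv|E(G)|-\#(B_0)-|V|\equiv0\pmod2.\]

Let $B$ be obtained from $B_1$ by flipping the switches $S_k$ for which $|I\cap\{1,\dots,k\}|$ is odd. The switches $S_0$ and $S_m$ are not flipped, and $J_k$ is crossed exactly when $k\in I$.

To read the links of $B$, replace each path at a pole and each strand by a single edge joining its ends. The edges coming from poles, and from junctions that are not crossed, are unchanged. For $k\in I$, an edge $ab$ of the spine and an edge $a'b'$ of a stray cycle are replaced by $ab'$ and $a'b$. Perform these replacements one at a time. Each concerns a different stray cycle, and merges it with the cycle containing the spine. At the end, no stray cycle is left, and the cycles of $B_0$ have not been touched.
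\end{proof}

The surface given by Theorem \ref{th:main} is orientable: orient the faces of $A$ along the arcs and those of $B$ against them. We can now deduce the corollaries.

\begin{proof}[Proof of Corollary \ref{cor:latin}]
Orient $K_{n,n,n}$ as in setting (b). It is $(1,0)$-typical, all its triangles are directed, and $3n^2\equiv3n\pmod2$. So Theorem \ref{th:main} applies to every Latin square.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sts}]
Give each triple of $A$ one of its two cyclic orientations, independently and uniformly, and let $G$ be the resulting tournament. For disjoint $X,Y$ of bounded size, all but $O(1)$ vertices belong to $N_G(X,Y)$ with probability $2^{-|X|-|Y|}$. By concentration, we can fix the orientations so that $G$ is $(1/2,o(1))$-typical. The number $|E(G)|-|V|=n(n-3)/2$ is even exactly when $n\equiv3\pmod4$. Theorem \ref{th:main} thus gives the orientable statement.

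For the nonorientable one, consider the two decompositions
\[T=\{abc,\ ab'c',\ a'bc',\ a'b'c\},\qquad T'=\{abc',\ ab'c,\ a'bc,\ a'b'c'\}\]
of an octahedron. Orient the triples of $T$ cyclically, the first two as $a\to b\to c\to a$ and $a\to c'\to b'\to a$. By typicality, we can embed this oriented octahedron in $G$, one vertex at a time, so that no three of its vertices form a block.

At each of its five vertices other than $a$, wire together the two ends of one corner of $T$. If $n\equiv3\pmod4$, do the same at $a$. Let $B_0$ consist of $T$ and the wires given by Lemma \ref{lem:wire}, which use three triangles each. Then $|B_0|\le22$, and $\#(B_0)$ equals $6$ if $n\equiv3\pmod4$ and $5$ otherwise. Proposition \ref{prop:ext} gives a decomposition $B\supset B_0$. We claim that the Steiner triple system $B'=(B\setminus T)\cup T'$ is the required mate.

At a wired vertex, the link for $B$ has two cycles, and each contains one corner of $T$. Passing to $T'$ merges them. If $a$ is not wired, its link for $B$ is one cycle. This cycle alternates between out-neighbours and in-neighbours, so it reads $b,c,\dots,c',b',\dots$. Passing to $T'$ reverses the segment from $c$ to $c'$ and leaves one cycle. The other links do not change, so $(A,B')$ is a biembedding.

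Suppose that its faces can be oriented coherently. Give a block the sign $+$ if its orientation agrees with $G$, and $-$ otherwise. A face of $B'$ is a directed triangle of $G$ if and only if its three neighbouring blocks have the same sign. Around a vertex outside the octahedron all faces of $B'$ are directed, so all blocks through this vertex have the same sign. Any two such vertices lie in a common block, and every block contains such a vertex. Hence all blocks have the same sign, and $abc'$ is directed. This is impossible, since $a\to b$ and $a\to c'$.
\end{proof}

\section{Discussion about optimality}

\subsection{Conditions that cannot be removed}

\begin{itemize}
\item The parity condition is necessary by \eqref{eq:parity}. When it fails, the set $I$ of Step 5 has odd size. Dropping one of its elements gives a decomposition in which one link has two cycles and all others have one. So, for large $n\equiv1,9\pmod{12}$, every STS$(n)$ has a biembedding in an orientable surface with two points identified.

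\item Some lower bound on the order is needed. The STS$(7)$ has no nonorientable biembedding, because $K_7$ does not embed in the Klein bottle \cite{Ringel}. The Cayley table of $C_2\times C_2$ has no mate \cite{GKn}.

\item In contrast with \cite{GMS}, the orientations of the triples cannot be prescribed freely, so typicality cannot simply be dropped. Take any STS$(n)$ with $n\ge7$, and orient one block as $x\to y\to w\to x$. On the other points, $A_x\cup A_y$ is a union of even cycles, which we colour properly in red and blue. Orient every other block through $x$ or $y$ so that the arc leaving $x$ or $y$ goes to the red point. Then $x\to y$ lies in only one directed triangle. Every decomposition contains this block, and its link at $x$ has a cycle of length two.
\end{itemize}

\subsection{What is not covered}

Our threshold for $n$ depends on Theorem \ref{th:keevash} and is very large, so moderate orders remain open. Also, we construct the mate rather than prescribe it. The stronger conjecture that any two STS$(n)$ with $n\ge9$ can be biembedded in a nonorientable surface after relabelling one of them, see \cite{BGG}, is not settled here.

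\end{document}
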